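\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\tG}{\widetilde G}
\newcommand{\eps}{\epsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Anomalous Fick law for periodic\\ infinite horizon Lorentz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
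We show that the stationary current through a periodic infinite horizon Lorentz tube of length $L$ is $(\Sigma\log L+O(1))/L$, where $\Sigma$ is the variance in the superdiffusive central limit theorem. Thus the conductivity diverges logarithmically. We also obtain the density profile up to the boundary, exact asymptotics for transmission and survival probabilities, and convergence to the Brownian meander. The results extend to a class of reversible systems modelled by Young towers.
\end{abstract}

\section{Introduction}\label{sec:intro}

Fick's law predicts that the stationary current through a sample of length $L$, held between reservoirs at different densities, is of order $1/L$. Deriving such laws, or their failure, from deterministic dynamics is a basic problem of nonequilibrium statistical mechanics~\cite{BLR}. Random Lorentz gases at low density were treated by Lebowitz \& Spohn~\cite{LS} and by Basile \emph{et al.}~\cite{BNPP}. For periodic Lorentz tubes with \emph{finite} horizon, Dolgopyat, Sz\'asz \& Varj\'u~\cite{DSV} showed that the probability of crossing the tube is asymptotic to a multiple of $1/L$. Dolgopyat \& N\'andori~\cite{DN} then obtained the linear density profile, and proved that a particle conditioned to avoid the boundary converges to the Brownian meander. See also~\cite{NT}.

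When the horizon is \emph{infinite}, as it is for the square lattice of discs, the free flight has infinite variance. Much is known in the absence of boundaries. Sz\'asz \& Varj\'u~\cite{SV} proved central and local limit theorems, P\`ene \& Terhesiu~\cite{PT21,PT25} obtained error terms and mixing, and Melbourne, P\`ene \& Terhesiu~\cite{MPT} proved local large deviations. Chernov \& Dolgopyat~\cite{CD} proved the invariance principle and found the current driven by a small external field. These results do not determine the current driven by reservoirs, and we know of no infinite horizon counterpart of the crossing and conditioned limit theorems in~\cite{DSV,DN}. In a stochastic analogue, molecular flow between diffusely reflecting plates, a transmission probability of order $\log L/L$ goes back to Clausing~\cite{Cl}. Here we prove this law, with its exact constant, for the deterministic Lorentz gas.

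Let $(T,M,\mu)$ be the collision map of a dispersing billiard on a table $Q\subset\T^2$, with its Liouville probability measure (see Section~\ref{sec:setup}). The Lorentz tube is the lift of $Q$ to $\R\times\T$. Choose one lift of each scatterer. The translates of these lifts by $(x,0)$ form \emph{cell} $x\in\Z$, and $\kappa:M\to\Z$ denotes the change of cell during a free flight.

A \emph{corridor} is a maximal open strip in the planar lift of $Q$. Modulo $\Z^2$ there are finitely many corridors $C$, each with a width $d_C$ and a primitive direction $w_C=(w_{C,1},w_{C,2})\in\Z^2$. Set
\[
\Sigma=\frac1{|\partial Q|}\sum_C\frac{d_C^2\,w_{C,1}^2}{|w_C|},
\qquad a_n=\sqrt{\Sigma\, n\log n}.
\]
We assume throughout that some corridor is not vertical, so that $\Sigma>0$. A particle starting in cell $x$ makes its $n$'th collision in cell $x_n=x+\sum_{j<n}\kappa\circ T^j$, and $x_n/a_n$ is asymptotically standard normal~\cite{SV}. Define
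\[
\tau=\min\{n\ge0:x_n\le0\},\qquad \tau_L=\min\{n\ge0:x_n\notin[1,L]\}.
\]
Let $\cT_{x,L}=\{x_{\tau_L}>L\}\subset M$ be the event of transmission, and let $\rho_L(x)=\mu(\cT_{x,L})$.

The sample consists of the cells $1,\dots,L$. Scatterers outside it absorb the particles that hit them, and each cell to its left emits particles at unit rate with distribution~$\mu$. The stationary current is then
\[
J_L=\sum_{x\ge1}j_L(x),\qquad j_L(x)=\mu\big(\{\kappa\ge x\}\cap T^{-1}\cT_{x,L}\big).
\]
Here $j_L(x)$ is the contribution of the particles whose first collision is in cell $x$. By time reversal, the stationary collision rate in cell $x$ is $1-\rho_L(x)$. Our main result is the following.

\begin{thm}[Current]\label{thm:J}
As $L\to\infty$,
\[
J_L=\frac{\Sigma\log L+O(1)}{L}.
\]
Moreover, uniformly in $1\le m\le L$,
\[
\sum_{x=1}^m j_L(x)=\frac{\sqrt{\log L}}{L}\big(\Sigma\sqrt{\log m}+O(1)\big).
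\]
\end{thm}

The density profile is linear in the bulk but not near the boundary. Put
\[
\Lambda(x)=\log(e+x),\qquad V(x)=x\Lambda(x)^{-1/2},\qquad W(x)=x\Lambda(x)^{-3/2}.
\]

\begin{thm}[Density profile]\label{thm:rho}
There are numbers $h(x)>0$, $x\ge1$, with $h(x)=V(x)+O(W(x))$, such that uniformly in $1\le x\le L$,
\[
\rho_L(x)=\frac{h(x)}{V(L)}\Big(1+O\Big(\frac1{\log L}\Big)\Big).
\]
In particular, $\rho_L(x)=x/L+O(1/\log L)$.
\end{thm}

Finally, we consider a source in a fixed cell with an arbitrary continuous density. Let $B_n\in C[0,1]$ be the polygonal path with $B_n(j/n)=x_j/a_n$, and let $B^+$ be the standard Brownian meander. Write $I(\varphi)=\int_0^1(1-s)\varphi(s)\,ds$.

\begin{thm}[Localised sources]\label{thm:source}
For each $x\ge1$ there is a Borel measure $h_x$ on $M$, of mass $h(x)$, such that for all $v\in C(M)$, all $\varphi\in C[0,1]$ and all bounded continuous $g:C[0,1]\to\R$,
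\begin{align*}
&\lim_{L\to\infty}\frac{L}{\sqrt{\log L}}\int_{\cT_{x,L}}v\,d\mu=h_x(v),\\
&\lim_{L\to\infty}\frac{\Sigma\sqrt{\log L}}{L}\int_M v\sum_{n<\tau_L}\varphi(x_n/L)\,d\mu=h_x(v)\,I(\varphi),\\
&\lim_{n\to\infty}\sqrt{\pi\Sigma n}\int_{\{\tau>n\}}v\,g(B_n)\,d\mu=h_x(v)\,\E g(B^+).
\end{align*}
In particular, $\mu(\tau>n)\sim h(x)/\sqrt{\pi\Sigma n}$.
\end{thm}

\begin{rmk}
(a) The formula for $J_L$ also holds for the tube $(0,L)\times\T$ with open ends, or equivalently for a slab of the planar Lorentz gas (Remark~\ref{rmk:slab}). Take, for example, discs of radius $r\in(8^{-1/2},\frac12)$ centred in the unit squares. A particle entering with uniform position and the cosine law crosses $L$ columns of discs with probability $(1-2r)^2L^{-1}\log L+O(L^{-1})$.

(b) A localised source produces a current of order $\sqrt{\log L}/L$ and a linear profile of height of order $1/\sqrt{\log L}$. So even the order of the current depends on how the particles are injected. For both kinds of source, the ratio of current to density gradient is asymptotic to $\Sigma\log L$. Theorem~\ref{thm:J} explains the difference: for $0<s\le1$, the particles whose first collision is at depth at most $L^s$ carry an asymptotic fraction $\sqrt s$ of the current. Almost all of the current therefore enters along the corridors.

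(c) For independent symmetric steps, the function $V$ and the rate $n^{-1/2}$ come from Wiener--Hopf theory~\cite[Chapter~XII]{Feller}. A related collimation effect for random reflections was proved by Burdzy \& Tadi\'c~\cite{BT}. Those arguments use independence.

(d) We do not identify the constant term in $LJ_L$. For localised sources we obtain the profile after integration against test functions, whereas the finite horizon result in~\cite{DN} holds cell by cell.
\end{rmk}

Like the operator renewal technique of~\cite{MPT}, which builds on~\cite{Sarig,Gouezel}, the proofs split orbits into excursions from the base of the Young tower. On the base, the transfer operator sends locally constant $L^1$ functions to Lipschitz functions. The twisted renewal operator is therefore $C^1$, and its leading eigenvalue differs from a characteristic function by $O(t^2)$ although the variance is infinite~\cite[Propositions~5.1 and~5.11]{MPT}.

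An absorbing boundary destroys translation invariance, so we use the Lipschitz bound to prove an analogous estimate in physical space. Proposition~\ref{prop:key} replaces the renewal operator with absorption by an explicit nonlocal operator on the half-line, for which $V$ is almost harmonic. We then correct $V$ to a harmonic function and use optional stopping. This last scheme is due to Denisov \& Wachtel~\cite{DW}, and was developed in~\cite{GLL} for Markov walks with more than two moments. Our correctors are a form of Gordin's martingale approximation~\cite{Gordin}.

Section~\ref{sec:setup} describes the tower and an associated Markov chain, and Section~\ref{sec:long} deals with long flights. The key estimates are formulated in Section~\ref{sec:key}, with proofs in Section~\ref{sec:pfkey}. The three theorems are deduced in Section~\ref{sec:main}, and Section~\ref{sec:abs} gives an abstract version.

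\paragraph{Notation}
Both $A\ll B$ and $A=O(B)$ mean that $|A|\le CB$, and $A\asymp B$ means that $A\ll B\ll A$. Constants may depend on the billiard and on the test functions. Unless a starting point has been fixed, they do not depend on it. The length $L$ is an integer, and $L\ge3$ unless stated otherwise.

\section{Set up}\label{sec:setup}

The table $Q$ is the complement in $\T^2$ of finitely many convex scatterers with disjoint closures, bounded by $C^3$ curves of positive curvature. We take $M=\partial Q\times[-\frac\pi2,\frac\pi2]$ and $d\mu=(2|\partial Q|)^{-1}\cos\phi\,dr\,d\phi$. The involution $\iota(r,\phi)=(r,-\phi)$ preserves $\mu$ and reverses time:
\begin{equation}\label{eq:rev}
T\circ\iota=\iota\circ T^{-1},\qquad \kappa\circ\iota=-\kappa\circ T^{-1}.
\end{equation}
In particular, $\kappa$ has a symmetric distribution.

By~\cite{Young,Chernov}, $T$ is modelled by a Young tower with exponential tails, and by~\cite{SV}, $\kappa$ is locally constant on the tower. We need the following features of this model; compare~\cite[Section~2]{MPT}.
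\begin{itemize}
\item There is a full-branch Gibbs--Markov map $F:Y\to Y$ with invariant probability measure $\mu_Y$ and countable partition $\alpha$. Each $y\in Y$ has one preimage $y_a$ in each $a\in\alpha$. The transfer operator is $Rv(y)=\sum_a\xi(y_a)v(y_a)$, where $R1=1$ and
\begin{equation}\label{eq:GM}
\xi(y_a)\asymp\mu_Y(a).
\end{equation}
On the space of functions that are Lipschitz for the symbolic metric, $R^n$ converges exponentially fast to $v\mapsto\int v\,d\mu_Y$.
\item There is a return time $\sigma:Y\to\Z^+$ with exponential tails which is \emph{locally constant}, that is, constant on each $a\in\alpha$. The one-sided tower is $\Delta=\{(y,\ell):0\le\ell<\sigma(y)\}$. The tower map $f$ raises the level by one, and sends $(y,\sigma(y)-1)$ to $(Fy,0)$. It preserves $\mu_\Delta=\bar\sigma^{-1}\mu_Y\times\text{counting}$, where $\bar\sigma=\int\sigma\,d\mu_Y$.
\item There is a two-sided tower $(\hat f,\hat\Delta,\hat\mu)$ with measure-preserving semiconjugacies $\hat\pi:\hat\Delta\to M$ and $\bar\pi:\hat\Delta\to\Delta$. The fibres of $\bar\pi$ are stable leaves, so the diameter of $T^n\hat\pi(\bar\pi^{-1}\zeta)$ tends to zero uniformly in $\zeta\in\Delta$. Also $-\kappa\circ\hat\pi=\kappa^*\circ\bar\pi$, where $\kappa^*:\Delta\to\Z$ is constant on each set $a\times\{\ell\}$.
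\end{itemize}

If $u\in L^1(Y)$ is locally constant, then the Lipschitz norm of $Ru$ is $O(\|u\|_1)$ by~\cite[Proposition~5.1]{MPT}. Hence there is $\gamma\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\big\|R^nu-\textstyle\int u\,d\mu_Y\big\|_\infty\ll\gamma^n\|u\|_1\quad\text{for $n\ge1$}.
\end{equation}
For such $u$, define $Zu=\sum_{n\ge1}(R^nu-\int u\,d\mu_Y)$. Then
\begin{equation}\label{eq:Z}
\|Zu\|_\infty\ll\|u\|_1,\qquad Ru+RZu=Zu+\textstyle\int u\,d\mu_Y.
\end{equation}

The transfer operator of $f$ is the transition operator of a Markov chain $(\zeta_n)$ on $\Delta$. This chain moves from $(y,\ell)$ to $(y,\ell-1)$ if $\ell\ge1$, and from $(y,0)$ to $(y_a,\sigma(a)-1)$ with probability $\xi(y_a)$.

\begin{prop}\label{prop:chain}
The chain with $\zeta_0\sim\mu_\Delta$ can be coupled with a random point $\omega\sim\mu$ so that $\kappa(T^{n-1}\omega)=\kappa^*(\zeta_n)$ for all $n\ge0$. Moreover, for each $v\in C(M)$ there are bounded measurable functions $v_k$ on $\Delta$ with $\|v(\omega)-v_k(\zeta_k)\|_\infty\to0$ as $k\to\infty$.
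\end{prop}

\begin{proof}
The natural extension of $\hat f$ provides a stationary sequence $\hat\zeta_n\sim\hat\mu$ with $\hat f\hat\zeta_{n+1}=\hat\zeta_n$. Put $\zeta_n=\bar\pi\hat\zeta_n$. Since $f\zeta_{n+1}=\zeta_n$, conditioning on $\zeta_0,\dots,\zeta_n$ is the same as conditioning on $f\zeta_{n+1}$. So $(\zeta_n)$ is the required chain.

Let $\omega=\iota\hat\pi\hat\zeta_0$. Then $T^{n-1}\omega=\iota T\hat\pi\hat\zeta_n$, and the first claim follows from~\eqref{eq:rev}. Also $\omega\in\iota T^k\hat\pi(\bar\pi^{-1}\zeta_k)$, so we may take $v_k(\zeta_k)=\E(v(\omega)\,|\,\zeta_k)$.
\end{proof}

Accordingly, we also write $x_n=x+\kappa^*(\zeta_1)+\dots+\kappa^*(\zeta_n)$, and define $\tau$, $\tau_L$ and $B_n$ from this walk. Probability and expectation given $(x_0,\zeta_0)=(x,\zeta)$ are denoted by $\P_{x,\zeta}$ and $\E_{x,\zeta}$. We identify $y\in Y$ with $(y,0)$.

\section{Long flights}\label{sec:long}

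Two further facts about the billiard are required. Both are essentially in~\cite{SV}; see also~\cite{PT21} for the error term in the first.

\begin{prop}\label{prop:tails}
Let $b>0$. For real $k\ge1$ and integers $r$ with $1\le|r|\le b\log k$,
\begin{gather}
\mu(\kappa\ge k)=\tfrac12\Sigma k^{-2}+O(k^{-3}),\label{eq:tail}\\
\mu\big(|\kappa|\ge k,\ |\kappa|\circ T^r\ge k^{9/10}\big)\ll k^{-2-2/45}.\label{eq:two}
\end{gather}
\end{prop}

\begin{proof}
Every sufficiently long flight crosses a corridor $C$ at a small angle $\theta$, see~\cite{SV}. Each side of $C$ touches scatterers periodically, so the part of the flight outside $C$ has bounded length. Hence
\[
|\kappa|=\frac{d_C|w_{C,1}|}{|w_C|\,\theta}+O(1).
\]
By invariance of the Liouville flux, the flights that enter $C$ through a given side, at an angle at most $\theta$ to a given orientation of $C$, have measure $|w_C|(1-\cos\theta)/(2|\partial Q|)$. Summing over the two sides and over $C$ gives~\eqref{eq:tail}.

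By~\cite[Lemma~16]{SV}, in the form used in~\cite[Section~3]{MPT},
\[
\mu\big(|\kappa|=q,\ |\kappa|\circ T^r\ge q^{4/5}\big)\ll q^{-3-2/45}\quad\text{for $1\le|r|\le b\log q$}.
\]
To obtain~\eqref{eq:two}, sum this over $k\le q\le k^{9/8}$ and use~\eqref{eq:tail} for larger $q$.
\end{proof}

An excursion of the chain that ends at $y\in Y$ makes the steps $\kappa^*(y,\sigma(y)-1),\dots,\kappa^*(y,0)$, in this order. Define locally constant functions on $Y$ by
\[
X=\sum_{\ell<\sigma}\kappa^*(\cdot,\ell),\qquad
\underline X=\min_{0\le j<\sigma}\sum_{j\le\ell<\sigma}\kappa^*(\cdot,\ell),\qquad
\psi=\sum_{\ell<\sigma}|\kappa^*(\cdot,\ell)|.
\]
These are the displacement, the lowest point and the total length of the excursion. Let $\psi'=\psi-\max_\ell|\kappa^*(\cdot,\ell)|$, and set
\[
\eta=\tfrac1{70},\qquad c=\bar\sigma\Sigma,\qquad \cE_k=\{\psi\ge k,\ \psi'\ge k^{1-\eta}\}.
\]
The next result says that a long excursion essentially consists of one flight.

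\begin{prop}\label{prop:exc}
For real $k\ge1$,
\begin{itemize}
\item[(a)] $\mu_Y(\psi\ge k)\ll k^{-2}$, and hence $\sigma\psi\in L^p(Y)$ for all $p<2$;
\item[(b)] $\int_{\cE_k}\sigma\psi\,d\mu_Y\ll k^{-1-\eta}$;
\item[(c)] $\int X\,d\mu_Y=0$ and $\mu_Y(\pm X\ge k)=\frac12ck^{-2}+O(k^{-2-\eta})$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $k$ is large. Choose $b$ with $\mu_Y(\sigma>b\log k)\ll k^{-3}$ and put $K=k/(b\log k)$. On $\cE_k\cap\{\sigma\le b\log k\}$, the largest step has size at least $K$, and another step has size at least $k^{1-\eta}/(b\log k)\ge K^{9/10}$. By~\eqref{eq:two},
\[
\mu_Y(\cE_k)\ll k^{-3}+\sum_{1\le|r|\le b\log k}\mu\big(|\kappa|\ge K,\ |\kappa|\circ T^r\ge K^{9/10}\big)\ll k^{-2-3\eta}.
\]
Put $k_\pm=k\pm k^{1-\eta}$. On $\{\psi\ge k\}\setminus\cE_k$ there is a step of size at least $k_-$, so (a) follows from~\eqref{eq:tail} and the exponential tails of $\sigma$. H\"older's inequality, with $p$ close to $2$, now gives~(b).

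Let $n_k(y)$ be the number of levels $\ell$ with $\kappa^*(y,\ell)\ge k$. Then $\int n_k\,d\mu_Y=\bar\sigma\mu(\kappa\ge k)$ and
\[
n_{k_+}-k^{-1}\psi1_{\cE_k}\le 1_{\{X\ge k\}}\le n_{k_-}+1_{\cE_k}.
\]
Integration gives the tail of $X$, and $-X$ is treated in the same way. Finally, $\int X\,d\mu_Y=-\bar\sigma\int\kappa\,d\mu=0$.
\end{proof}

\section{Key estimates for the absorbed walk}\label{sec:key}

For $x\ge1$, $\zeta\in\Delta$ and $\varphi\in C^1[0,1]$, define
\[
p_L(x,\zeta)=\P_{x,\zeta}(x_{\tau_L}>L),\qquad
\cG_L\varphi(x,\zeta)=\E_{x,\zeta}\sum_{n<\tau_L}\varphi(x_n/L).
\]
Let $\cM_n^{x,\zeta}$ be the finite measure $\sqrt{\pi\Sigma n}\,\P_{x,\zeta}(B_n\in\cdot\,,\ \tau>n)$ on $C[0,1]$, and let $\cM$ be the law of $B^+$. Set
\[
r_L(x)=\frac{x^2}L+W(x)+\frac{\lambda_LV(x)}{\sqrt{\log L}},
\]
where $\lambda_L=1$ if $\varphi(0)=0$ and $\lambda_L=1+\log\log L$ otherwise. Note that $V$ and $W$ are increasing and $1$-Lipschitz on $[0,\infty)$.

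\begin{lemma}\label{lem:key}
There is a measurable function $H:\Z^+\times Y\to[0,\infty)$ such that at all points $(x,y)\in\Z^+\times Y$,
\begin{itemize}
\item[(a)] $H=V(x)+O(W(x))$;
\item[(b)] $V(L)p_L=H+O(V(x)/\log L)$ if $x\le L$;
\item[(c)] $\Sigma L^{-1}(\log L)\,\cG_L\varphi=L\,I(\varphi)p_L+O(r_L(x))$ if $x\le L$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:key2}
We have $\P_{x,y}(\tau>n)\ll V(x)/\sqrt n$ for $x,n\ge1$, $y\in Y$. For fixed $(x,y)$, the measures $\cM_n^{x,y}$ converge weakly to $H(x,y)\cM$.
\end{lemma}

Starting from $\zeta=(y,\ell)$, the first $\ell$ steps are deterministic and end on the base. We extend $H$ to $\Z^+\times\Delta$ by
\[
H(x,\zeta)=1_{\{\tau>\ell\}}H(x_\ell,y).
\]
This is the analogue of applying the operator $\widehat A$ in the renewal decomposition of~\cite{MPT}. Write $D(\zeta)=\sum_{i<\ell}|\kappa^*(y,i)|$ and $\sigma(\zeta)=\sigma(y)$. By Proposition~\ref{prop:exc}(a), both functions lie in $L^{3/2}(\Delta)$.

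\begin{cor}\label{cor:tower}
At all points $(x,\zeta)\in\Z^+\times\Delta$,
\begin{itemize}
\item[(a)] $|H-V(x)|\ll W(x)+D$;
\item[(b)] $|V(L)p_L-H|\ll V(x+D)/\log L+D\,1_{\{x+D>L\}}$ if $x\le L$;
\item[(c)] $|\Sigma L^{-1}(\log L)\,\cG_L\varphi-L\,I(\varphi)p_L|\ll\sigma+r_L(\min\{x+D,L\})$;
\item[(d)] $\cM_n^{x,\zeta}$ has mass $O(x+D+\sigma)$ and converges weakly to $H(x,\zeta)\cM$.
\end{itemize}
\end{cor}

\begin{proof}
The points $x_0,\dots,x_\ell$ lie in an interval of length $D$. If $D<x/2$, then $\tau>\ell$ and (a) follows from Lemma~\ref{lem:key}(a). Otherwise, $H$ and $V(x)$ are both $O(D)$.

Suppose that $x_0,\dots,x_\ell\le L$. Then either $\tau\le\ell$ and $p_L=H=0$, or Lemma~\ref{lem:key} applies at $(x_\ell,y)$. The first $\ell$ steps contribute $O(\sigma)$ to $\cG_L\varphi$. This gives (b) and (c) in this case.

Suppose instead that one of these points exceeds $L$, so $x+D>L$. Then $\cG_L\varphi\ll\sigma$ and $Lp_L\le r_L(L)$, which gives (c). If $x\le L$ and $D\le L/2$, then $p_L=1$ and $|x_\ell-L|\le D$, so $H=V(L)+O(W(L)+D)$. If $x\le L$ and $D>L/2$, then $V(L)$ and $H$ are $O(D)$. This gives (b).

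In (d), the bound on the mass is trivial for $n\le2\ell$ and follows from Lemma~\ref{lem:key2} for $n>2\ell$. Prefixing a fixed finite path changes $B_n$ only by a rescaling and a time change that tend to the identity, and by a uniformly small error. The weak limit is therefore unchanged.
\end{proof}

\section{Proof of Lemmas~\ref{lem:key} and~\ref{lem:key2}}\label{sec:pfkey}

In this section the walk starts at $(x,y)$ with $y\in Y$, and we omit the subscripts on $\P$ and $\E$. Let $y=y_0,y_1,\dots$ be the successive visits to the base. The $j$'th visit takes place at time $\sigma_j=\sum_{i=1}^j\sigma(y_i)$ and position $S_j=x+\sum_{i=1}^jX(y_i)$. The chain $(y_j)$ has transition operator $R$. By~\eqref{eq:Z}, for locally constant $u\in L^1(Y)$,
\begin{equation}\label{eq:mart}
\delta_j(u)=u(y_j)-\textstyle\int u\,d\mu_Y+Zu(y_j)-Zu(y_{j-1}),\quad j\ge1,
\end{equation}
is a sequence of martingale differences.

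\subsection{Renewal operators with absorption}

Define
\begin{align*}
\cR U(x,y)&=\sum_a\xi(y_a)\,U(x+X(a),y_a),\\
\cK U(x,y)&=\sum_a\xi(y_a)1_{\{x+\underline X(a)>0\}}\,U(x+X(a),y_a).
\end{align*}
On functions $e^{-itx}v(y)$, the operator $\cR$ acts as the twisted renewal operator $\widehat R(1,t)$ of~\cite{MPT}. Its absorbed version satisfies $\cK^jU(x,y)=\E[U(S_j,y_j);\tau>\sigma_j]$ for $x\ge1$.

Call $G:\R\to\R$ \emph{admissible} if it is Lipschitz, vanishes on $(-\infty,0]$, and is $C^2$ on $(0,\infty)$. For such $G$ and $x\in\Z$, put
\[
u_x=G(x+X)-G(x),\qquad \tG(x,y)=G(x)+Zu_x(y).
\]
By~\eqref{eq:Z}, $\tG=G+O(\Lip G)$. Finally, let
\[
\cL G(x)=\frac c2\int_1^\infty\frac{G'(x+t)-G'(x-t)}{t^2}\,dt.
\]

\begin{prop}\label{prop:key}
There is $C>0$ such that for all admissible $G$, $x\ge1$ and $y\in Y$,
\[
|(\cK\tG-\tG)(x,y)-\cL G(x)|\le C\Big(\sup_{[x/2,3x/2]}|G''|+x^{-1-\eta}\Lip G\Big).
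\]
\end{prop}

\begin{proof}
Denote the supremum by $G_2$.

\smallskip\noindent{\bf Step 1.} By~\eqref{eq:Z},
\[
(\cR\tG-\tG)(x,y)=\int u_x\,d\mu_Y+\sum_a\xi(y_a)\,Z(u_{x+X(a)}-u_x)(y_a).
\]
By~\eqref{eq:GM} and~\eqref{eq:Z}, the sum is bounded by a constant times
\[
\iint|G(x+X+X')-G(x+X)-G(x+X')+G(x)|\,d\mu_Y\,d\mu_Y,
\]
where $X'$ is an independent copy of $X$. If $|X|,|X'|\le x/4$, the integrand is at most $G_2|X||X'|$. It is always at most $2\Lip G\,\min\{|X|,|X'|\}$. Hence the double integral is $O(G_2+x^{-2}\Lip G)$. No second moment is needed here.

\smallskip\noindent{\bf Step 2.} Since $X$ has mean zero, $\int u_x\,d\mu_Y$ equals
\[
\int_0^\infty\Big\{\big(G'(x+t)-G'(x)\big)\mu_Y(X\ge t)+\big(G'(x)-G'(x-t)\big)\mu_Y(X\le-t)\Big\}\,dt.
\]
Replacing both tails by $\frac12ct^{-2}1_{\{t\ge1\}}$ produces $\cL G(x)$. By Proposition~\ref{prop:exc}(c), the error is at most a constant times
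\[
G_2\int_0^{x/2}\frac{t\,dt}{(1+t)^{2+\eta}}+\Lip G\int_{x/2}^\infty\frac{dt}{t^{2+\eta}}\ll G_2+x^{-1-\eta}\Lip G.
\]

\smallskip\noindent{\bf Step 3.} Since $G$ vanishes on $(-\infty,0]$,
\[
|(\cR\tG-\cK\tG)(x,y)|\ll\Lip G\int_{\{\underline X\le-x\}}\big(1+(x+X)^+\big)\,d\mu_Y.
\]
On the domain of integration $\psi\ge x$. Also $(x+X)^+\le X-\underline X$, which is at most the sum of the positive steps, and so at most $\psi$. Outside $\cE_x$, the negative steps have total size at least $x>\psi'$. The largest step is then negative, and the positive steps sum to at most $\psi'<x^{1-\eta}$. By Proposition~\ref{prop:exc}(a,b), the integral is $O(x^{-1-\eta})$.
\end{proof}

\subsection{The harmonic function}

Set $\Theta(x)=x^{-1}\Lambda(x)^{-3/2}$.

\begin{prop}\label{prop:power}
Let $\beta\in\{\frac12,\frac32\}$, and let $G$ be the admissible function with $G(x)=x\Lambda(x)^{-\beta}$ for $x\ge0$. Then for $x\ge1$,
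\[
(\cK\tG-\tG)(x,y)=\frac{c(\frac12-\beta)}{x\Lambda(x)^\beta}+O\Big(\frac1{x\Lambda(x)^{\beta+1}}\Big).
\]
\end{prop}

\begin{proof}
We may assume that $x$ is large. Write $\Lambda=\Lambda(x)$. Differentiation gives
\[
G'(x)=\Lambda^{-\beta}+O(\Lambda^{-\beta-1}),\qquad
G''(x)=-\frac{\beta+O(\Lambda^{-1})}{x\Lambda^{\beta+1}},\qquad
G'''(x)\ll\frac1{x^2\Lambda^{\beta+1}}.
\]
By Proposition~\ref{prop:key}, it suffices to estimate the integral defining $\cL G(x)$.

For $1\le t\le x/2$, we have $G'(x+t)-G'(x-t)=2tG''(x)+O(t^2x^{-2}\Lambda^{-\beta-1})$. This range contributes $-2\beta x^{-1}\Lambda^{-\beta}+O(x^{-1}\Lambda^{-\beta-1})$.

Next, for all $s>0$,
\[
|G'(s)-\Lambda^{-\beta}|\ll\Lambda^{-\beta-1}\big(1+|\log(s/x)|\big)^3.
\]
For $s\ge\sqrt x$ this follows from the mean value theorem. For $s<\sqrt x$, the left side is bounded above and the right side is bounded below. Since $G'(x-t)=0$ for $t>x$, the range $t>x/2$ contributes
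\[
\Lambda^{-\beta}\int_x^\infty t^{-2}\,dt+O(x^{-1}\Lambda^{-\beta-1}).
\]
Add the two contributions and multiply by $c/2$.
\end{proof}

\begin{cor}\label{cor:H}
On $\Z^+\times Y$ we have $\sum_{j\ge0}\cK^j\Theta\ll W$. Moreover, there is a function $H\ge0$ with $\cK H=H$ and $H=V+O(W)$.
\end{cor}

\begin{proof}
By~\eqref{eq:GM} and Proposition~\ref{prop:exc}(a,c), $1-\cK1\asymp x^{-2}$. Let $U=\widetilde W+C$. If the constant $C$ is large enough, then $U\ge0$ and $U-\cK U\ge\frac12c\Theta$ for all $x\ge1$. Indeed, Proposition~\ref{prop:power} gives this for large $x$, and the term $C(1-\cK1)$ takes care of the remaining $x$. Telescoping yields $\sum_j\cK^j\Theta\le2U/c\ll W$.

Now let $U=\widetilde V+C\ge0$. By Proposition~\ref{prop:power} with $\beta=\frac12$, $\cK U-U=O(\Theta)$. Hence
\[
H=\lim_{j\to\infty}\cK^jU=U+\sum_{j\ge0}\cK^j(\cK U-U)
\]
exists, is nonnegative, and equals $V+O(W)$. Since $\cK^jU\ll V$ uniformly in $j$, dominated convergence gives $\cK H=H$.
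\end{proof}

We also need test functions on the scale $L$.

\begin{prop}\label{prop:macro}
Let $\Phi\in C^1(\R)$ vanish on $(-\infty,0]$ and have bounded derivatives of orders $1,2,3$ on $(0,\infty)$. Let $G(x)=L\Phi(x/L)$. Then $\tG=G+O(1)$, and for $1\le x\le L$,
\[
(\cK\tG-\tG)(x,y)=\frac{c\log L}L\,\Phi''(x/L)+O\Big(\frac{\lambda_L}L+\Theta(x)\Big),
\]
where $\lambda_L=1$ if $\Phi''(0+)=0$ and $\lambda_L=1+\log\log L$ otherwise.
\end{prop}

\begin{proof}
We have $\Lip G\ll1$, and the error in Proposition~\ref{prop:key} is $O(L^{-1}+\Theta(x))$. With $s=x/L$,
\[
\cL G(x)=\frac c{2L}\int_{1/L}^\infty\frac{\Phi'(s+t)-\Phi'(s-t)}{t^2}\,dt.
\]
The numerator is always $O(\min\{t,1\})$, and it equals $2t\Phi''(s)+O(t^2)$ for $t\le s$. If $\Phi''(0+)=0$, this expansion holds for all $t$ and the result follows.

In general there is an additional error $O(L^{-1}\log(L/x))$. This is $O(\lambda_L/L)$ for $x\ge L/(\log L)^3$, and $O(\Theta(x))$ for smaller $x$.
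\end{proof}

\subsection{Exit from an interval}

Let $1\le x\le L$. Let $N$ be the index of the excursion during which the walk leaves $[1,L]$, so $\sigma_{N-1}<\tau_L\le\sigma_N$. Write $\cT=\{x_{\tau_L}>L\}$. Each excursion has conditional probability $\gg L^{-2}$ of leaving the interval, so $\E N\ll L^2$. In particular, $\tau_L<\infty$ almost surely.

If $|U(x,y)|\ll x$, optional stopping gives
\begin{equation}\label{eq:stop}
\E[U(S_N,y_N);\tau>\sigma_N]=U(x,y)+\E\sum_{j<N}(\cK U-U)(S_j,y_j).
\end{equation}
By~\eqref{eq:GM}, if $w\ge0$ is locally constant in its second argument, then
\begin{equation}\label{eq:comp}
\E\sum_{j<N}w(S_j,y_{j+1})\ll\E\sum_{j<N}\int w(S_j,\cdot)\,d\mu_Y.
\end{equation}
By Corollary~\ref{cor:H},
\begin{equation}\label{eq:Theta}
\E\sum_{j<N}\Theta(S_j)\ll W(x).
\end{equation}
Finally, $\{\tau>\sigma_N\}\subset\cT$. On $\cT$, every position in the $N$'th excursion is within distance $\psi(y_N)$ of $L$.

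\begin{prop}\label{prop:apriori}
For all $L\ge x\ge1$, we have $p_L\ll V(x)/V(L)$ and $\E N\ll V(x)V(L)$.
\end{prop}

\begin{proof}
We may assume that $L$ is large. On $\cT\cap\{\psi(y_N)\le L/2\}$ we have $\tau>\sigma_N$ and $H(S_N,y_N)\gg V(L)$. Apply~\eqref{eq:stop} to $H$, and bound $\P(\psi(y_N)>L/2)$ using~\eqref{eq:comp}. This gives
\begin{equation}\label{eq:pL}
p_L\ll V(x)/V(L)+L^{-2}\,\E N.
\end{equation}
In Proposition~\ref{prop:macro}, choose $\Phi$ bounded with $\Phi(s)=s^2$ on $[0,1]$. By~\eqref{eq:stop} for $\tG$, together with~\eqref{eq:Theta} and~\eqref{eq:pL},
\[
\frac{\log L}L\,\E N\ll Lp_L+W(x)\ll V(x)\sqrt{\log L}+\frac{\E N}L.
\]
The last term can be absorbed on the left. Hence $\E N\ll V(x)V(L)$, and~\eqref{eq:pL} completes the proof.
\end{proof}

\begin{prop}\label{prop:over}
For $1\le x\le L$, we have $\E[\psi(y_N);\cT]\ll V(x)/\sqrt{\log L}$.
\end{prop}

\begin{proof}
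By Proposition~\ref{prop:apriori}, there is an integer $A$ such that $p_{AK}(x,y)\le\frac12$ whenever $x\le K$. Each time the walk is on the base at a position in $[1,K]$, follow it to the end of the excursion in which it leaves $[1,AK]$. This takes $O(V(K)^2)$ excursions on average, and results in absorption with probability at least $\frac12$. Hence, for every starting point,
\[
\E\,\#\{j:\tau>\sigma_j,\ S_j\le K\}\ll V(K)^2.
\]

So far we have used only the Gibbs--Markov structure and Proposition~\ref{prop:exc}, and these are unaffected by changing the sign of $\kappa^*$. Applying the last bound to the reflected walk $L+1-x_n$ shows that $\E\,\#\{j<N:L+1-S_j\le K\}\ll V(K)^2$. Summing over dyadic $K$, for every starting point in $[1,L]\times Y$,
\begin{equation}\label{eq:dyadic}
\E\sum_{j<N}\frac1{L+1-S_j}\ll\sum_{1\le2^i\le2L}2^{-i}V(2^i)^2\ll\frac L{\log L}.
\end{equation}

Transmission during excursion $j+1$ requires $\psi(y_{j+1})\ge L+1-S_j$. Since $\int_{\{\psi\ge k\}}\psi\,d\mu_Y\ll1/k$, it follows from~\eqref{eq:comp} that
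\[
\E[\psi(y_N);\cT]\ll\E\sum_{j<N}\frac1{L+1-S_j}.
\]
Split the sum at the first $j<N$ with $S_j>L/2$. By Proposition~\ref{prop:apriori} with $\lfloor L/2\rfloor$ in place of $L$, such a $j$ exists with probability $O(V(x)/V(L))$; this is trivial if $x>L/2$. By the strong Markov property and~\eqref{eq:dyadic},
\[
\E[\psi(y_N);\cT]\ll\frac{\E N}L+\frac{V(x)}{V(L)}\,\frac L{\log L}\ll\frac{V(x)}{\sqrt{\log L}}.\qedhere
\]
\end{proof}

\subsection{Completion of the proof of Lemma~\ref{lem:key}}

Part (a) is contained in Corollary~\ref{cor:H}. For (b), we claim that on $\cT$,
\[
\big|1_{\{\tau>\sigma_N\}}H(S_N,y_N)-V(L)\big|\ll W(L)+\frac{\psi(y_N)}{\sqrt{\log L}}.
\]
If $\psi(y_N)\le L/2$, this follows from (a) and the bound $V'\ll(\log L)^{-1/2}$ on $[L/2,\infty)$. Otherwise, both terms on the left are $O(V(3\psi(y_N)))$, which again suffices. By~\eqref{eq:stop} and Propositions~\ref{prop:apriori} and~\ref{prop:over},
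\[
|H(x,y)-V(L)p_L|\ll W(L)p_L+\frac{V(x)}{\log L}\ll\frac{V(x)}{\log L}.
\]
This proves (b).

For (c), we first pass from collisions to excursions. Since $\varphi$ is Lipschitz,
\[
\sum_{n<\tau_L}\varphi(x_n/L)=\sum_{j<N}\sigma(y_{j+1})\varphi(S_j/L)+O\Big(\sigma(y_N)+\frac1L\sum_{j<N}(\sigma\psi)(y_{j+1})\Big).
\]
By~\eqref{eq:comp}, for $b$ large,
\[
\E\sigma(y_N)\ll b\log L+\E N\int_{\{\sigma>b\log L\}}\sigma\,d\mu_Y\ll\log L.
\]
So the error above has mean $O(\log L+L^{-1}\E N)$. By~\eqref{eq:mart},
\[
\sigma(y_{j+1})=\bar\sigma+\delta_{j+1}(\sigma)+Z\sigma(y_j)-Z\sigma(y_{j+1}).
\]
The martingale differences contribute zero in mean. After summation by parts, the terms involving $Z\sigma$ contribute $O(1+L^{-1}\E N)$ in mean. Since $\E N\ll L^2/\log L$ and $c=\bar\sigma\Sigma$,
\begin{equation}\label{eq:occ}
\frac{\Sigma\log L}L\,\cG_L\varphi=\frac{c\log L}L\,\E\sum_{j<N}\varphi(S_j/L)+O(1).
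\end{equation}

Extend $\varphi$ to a compactly supported $C^1$ function on $[0,\infty)$. Apply Proposition~\ref{prop:macro} with $\Phi(s)=\int_0^s(s-t)\varphi(t)\,dt$ for $s\ge0$. Then $\Phi''=\varphi$, $G(L)=L\,I(\varphi)$ and $\tG(x,y)\ll1+x^2/L$. On $\cT$,
\[
1_{\{\tau>\sigma_N\}}\tG(S_N,y_N)=L\,I(\varphi)+O(\psi(y_N)),
\]
because $\Lip G\ll1$ and because $\tau\le\sigma_N$ forces $\psi(y_N)\ge L$. By~\eqref{eq:stop} and~\eqref{eq:Theta}, the right side of~\eqref{eq:occ} equals
\[
L\,I(\varphi)p_L+O\Big(\E[\psi(y_N);\cT]+\frac{x^2}L+\frac{\lambda_L\,\E N}L+W(x)\Big).
\]
The error is $O(r_L(x))$ by Propositions~\ref{prop:apriori} and~\ref{prop:over}.\qed

\subsection{Completion of the proof of Lemma~\ref{lem:key2}}

The invariance principle for the stationary billiard is due to~\cite{CD}. We need uniformity in the starting point, so we include a proof.

\begin{prop}\label{prop:wip}
For any sequence $y^{(n)}\in Y$, the law of $B_n$ under $\P_{0,y^{(n)}}$ converges weakly to the law of standard Brownian motion $B$.
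\end{prop}

\begin{proof}
Let $b_n=n^{1/2}(\log n)^{1/4}$ and $u=X1_{\{|X|\le b_n\}}$. With probability $1-O(n/b_n^2)=1-o(1)$, we have $\psi(y_j)\le b_n$ for all $1\le j\le n$. Also $n\int u\,d\mu_Y\ll n/b_n=o(a_n)$. So on this event, for all $1\le j\le n$, every position in the $j$'th excursion equals $\sum_{i\le j}\delta_i(u)+o(a_n)$.

The martingale differences $\delta_j(u)$ are $O(b_n)=o(a_n)$, and their conditional variances are $R(u^2)(y_{j-1})+O(1)$. By Proposition~\ref{prop:exc}(c), $\int u^2\,d\mu_Y\sim c\log n$. Put $w=R(u^2)-\int u^2\,d\mu_Y$. By~\eqref{eq:gap},
\[
\E[w(y_i)w(y_j)]\ll\gamma^{|i-j|}(\log n)^2.
\]
Hence, for each $t>0$, the sum of the conditional variances over $j\le tn/\bar\sigma$, divided by $a_n^2$, tends to $t$ in probability. By the martingale invariance principle~\cite[Theorem~3.2]{Helland}, the process $a_n^{-1}\sum_{j\le tn/\bar\sigma}\delta_j(u)$ converges to $B$ on compact time intervals.

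Finally, Doob's inequality applied to $\sum_j\delta_j(\sigma)$ shows that $\max_{j\le n}|\sigma_j-j\bar\sigma|$ is $O(\sqrt n)$ in $L^2$. The result follows by a change of time.
\end{proof}

By~\eqref{eq:comp} and Proposition~\ref{prop:apriori}, $\E\sigma_N\ll V(x)V(L)$. For $x\le L$, it follows that
\[
\P(\tau>n)\le p_L+\P(\sigma_N>n)\ll\frac{V(x)}{V(L)}+\frac{V(x)V(L)}n.
\]
Choose $L$ with $V(L)\asymp\sqrt n$. This gives the first assertion of Lemma~\ref{lem:key2} for $x\le L$, and for $x>L$ the assertion is trivial.

For the second assertion, we wait until the walk is at a small macroscopic distance from the boundary, as in~\cite{DN}. Fix $(x,y)$, a bounded Lipschitz function $g$ on $C[0,1]$, and $\eps\in(0,\frac14)$. Let $L=\lfloor\eps a_n\rfloor$, so that $V(L)\sim\eps\sqrt{2\Sigma n}$. Define
\[
\Omega=\cT\cap\{\sigma_N\le\sqrt\eps\,n\}\cap\big\{\psi(y_N)\le L/\sqrt{\log L}\big\}.
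\]
By Markov's inequality and Proposition~\ref{prop:over}, for large $n$,
\[
\P(\sigma_N>\sqrt\eps\,n)\ll\sqrt{\eps/n},\qquad
\P\big(\cT,\ \psi(y_N)>L/\sqrt{\log L}\big)\ll1/L=o(n^{-1/2}).
\]
Thus $\cT\setminus\Omega$ and $\{\tau>n\}\setminus\Omega$ both have probability $O(\sqrt{\eps/n})$ for large $n$. By Lemma~\ref{lem:key}(b), again for large $n$,
\begin{equation}\label{eq:Omega}
\sqrt n\,\P(\Omega)=\frac{H(x,y)}{\eps\sqrt{2\Sigma}}+O(\sqrt\eps).
\end{equation}

Put $s=\sigma_N/n$, and let $B_n'$ be the polygonal path with $B'_n(j/n)=(x_{\sigma_N+j}-S_N)/a_n$. On $\Omega$, we have $S_N/a_n\to\eps$ uniformly, and $B_n$ is within $2\eps$ of the path $t\mapsto B'_n((t-s)^+)$. Replacing $B_n$ by this path changes $\sqrt n\,\E[g(B_n);\Omega,\tau>n]$ by $O(\eps)$.

After this replacement, condition on the chain up to time $\sigma_N$. By Proposition~\ref{prop:wip}, and because the minimum of $B$ has a continuous distribution, the conditional expectation is
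\[
\E\Big[g\big(B((\,\cdot-s)^+)\big);\ \min_{[0,1-s]}B>-\eps\Big]+o(1)
\]
as $n\to\infty$, uniformly on $\Omega$. Here $s$ is held fixed in the expectation.

By~\cite[Theorem~2.1]{DIM}, $B$ conditioned on $\min_{[0,1]}B>-\eps$ converges weakly to $B^+$ as $\eps\to0$. By Brownian scaling and the reflection principle, the displayed expectation is therefore $\eps\sqrt{2/\pi}\,(\E g(B^+)+o(1))$ as $\eps\to0$, uniformly in $s\le\sqrt\eps$. Multiply by~\eqref{eq:Omega}, and let first $n\to\infty$ and then $\eps\to0$. We obtain
\[
\lim_{n\to\infty}\sqrt n\,\E[g(B_n);\tau>n]=\frac{H(x,y)}{\sqrt{\pi\Sigma}}\,\E g(B^+),
\]
as required.\qed

\section{Proof of the main results}\label{sec:main}

By Proposition~\ref{prop:chain},
\[
\rho_L(x)=\int_\Delta p_L(x,\cdot)\,d\mu_\Delta,\qquad
j_L(x)=\int_{\{\kappa^*\ge x\}}p_L(x,\cdot)\,d\mu_\Delta.
\]

\begin{prop}\label{prop:j}
For $1\le x\le L$,
\[
V(L)j_L(x)=\frac{\Sigma}{2x\sqrt{\Lambda(x)}}+O(\Theta(x)).
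\]
\end{prop}

\begin{proof}
By Corollary~\ref{cor:tower}(a,b), $V(L)p_L=V(x)+O(W(x)+D)$. In view of~\eqref{eq:tail}, it remains to estimate the integral of $D$. If $\kappa^*(y,\ell)\ge x$ and $y\notin\cE_x$, then the step at level $\ell$ is the largest one, so $D(y,\ell)\le\psi'(y)<x^{1-\eta}$. By Proposition~\ref{prop:exc}(b),
\[
\int_{\{\kappa^*\ge x\}}D\,d\mu_\Delta\le x^{1-\eta}\mu(\kappa\ge x)+\int_{\cE_x}\sigma\psi\,d\mu_Y\ll x^{-1-\eta}\ll\Theta(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
Let $h(x)=\int H(x,\cdot)\,d\mu_\Delta$. By Corollary~\ref{cor:tower}(a), $h=V+O(W)$. Since $D\in L^{3/2}$, the integral of $D\,1_{\{x+D>L\}}$ is $O(L^{-1/2})$ for $x\le L/2$ and $O(1)$ for $x>L/2$. In both cases it is $O(V(x)/\log L)$. Hence Corollary~\ref{cor:tower}(b) gives
\[
V(L)\rho_L(x)=h(x)+O(V(x)/\log L).
\]
The sets $\cT_{x,L}$ increase with $x$, so $\rho_L(x)\ge j_L(k)$ for every $k\ge1$. Fix $k$ large and let $L\to\infty$. Proposition~\ref{prop:j} shows that $h(x)>0$. Thus $h\asymp V$, and the main estimate follows.

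For the last assertion, note that $W(x)/V(L)\ll1/\log L$ and
\[
0\le\frac{V(x)}{V(L)}-\frac xL\le\frac xL\,\frac{\log(L/x)}{\Lambda(x)}\ll\frac1{\log L}.
\]
The final bound is checked separately for $x\ge\sqrt L$ and $x<\sqrt L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:J}]
The second formula follows by summing Proposition~\ref{prop:j} over $x\le m$. To obtain the sharper error in the first formula, we compare the current with the density.

Define the injection measure on $\Z^+\times\Delta$ by $\nu(\{x\}\times A)=\mu_\Delta(A\cap\{\kappa^*\ge x\})$. Then $J_L=\int p_L\,d\nu$. Consider the mass of injected particles that are in cell $x\in[1,L]$ at time $n<\tau_L$. By invariance of $\mu$, this is the probability that the backward trajectory from cell $x$ first leaves $[1,L]$ at step $n+1$, and does so on the left. By~\eqref{eq:rev}, the sum over $n$ is $1-\rho_L(x)$.

Take $\varphi(s)=s$, so that $I(\varphi)=\frac16$ and $\lambda_L=1$. By Theorem~\ref{thm:rho},
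\begin{equation}\label{eq:dens}
\int\cG_L\varphi\,d\nu=\sum_{x=1}^L(1-\rho_L(x))\frac xL=\frac L6+O\Big(\frac L{\log L}\Big).
\end{equation}

Now integrate Corollary~\ref{cor:tower}(c) against $\nu$. We have $x+D\le\psi(y)$ for $\nu$-almost every $(x,(y,\ell))$. Also, the projection of $\nu$ to $Y$ is at most $\psi\,d\mu_Y$. So the total error is bounded by a constant times
\[
\int_Y\psi\,\big(\sigma+r_L(\min\{\psi,L\})\big)\,d\mu_Y
\ll1+\sum_{2\le2^i\le2L}\Big(\frac{2^i}L+\frac1{i^{3/2}}+\frac1{\sqrt{i\log L}}\Big)\ll1.
\]
Here we split $\psi$ into dyadic ranges, and used $\int_{\{\psi\ge k\}}\psi\,d\mu_Y\ll1/k$ and $r_L(L)\ll L$. Together with~\eqref{eq:dens}, this gives $\frac16\Sigma\log L=\frac16LJ_L+O(1)$.
\end{proof}

\begin{rmk}\label{rmk:slab}
Let $A_0,A_1$ be disjoint sets of collisions in the infinite tube. A \emph{crossing} is an orbit segment that starts in $A_0$, ends in $A_1$, and meets neither set in between. Let $J(A_0,A_1)$ be the Liouville measure of the set of initial points of crossings.

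Enlarging $A_0$ and $A_1$, while keeping them disjoint, cannot decrease $J$. Indeed, each old crossing contains a first new one. The resulting map on initial points is injective and is piecewise a power of the collision map, so it preserves measure.

The current through the open tube $(0,L)\times\T$ is $J(A_0,A_1)$, where $A_0$ and $A_1$ consist of the collisions with horizontal coordinate at most $0$ and at least $L$ respectively. This coordinate differs from the cell number by a bounded amount. So the current lies between $J_{L+K}$ and $J_{L-K}$ for a fixed $K$, and equals $(\Sigma\log L+O(1))/L$.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:source}]
Assume first that $\varphi\in C^1[0,1]$. Let $\Psi$ denote any of the three families
\[
V(L)1_{\{x_{\tau_L}>L\}},\qquad
\frac{\Sigma\sqrt{\log L}}L\sum_{n<\tau_L}\varphi(x_n/L),\qquad
\sqrt{\pi\Sigma n}\,g(B_n)1_{\{\tau>n\}},
\]
and let $\Psi_\infty$ be $1$, $I(\varphi)$ or $\E g(B^+)$ respectively. Limits are taken as $L\to\infty$ or $n\to\infty$. By Corollary~\ref{cor:tower}, applied also with $\varphi=1$,
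\begin{equation}\label{eq:dom}
\E_{x,\zeta}\Psi\to\Psi_\infty H(x,\zeta),\qquad \E_{x,\zeta}|\Psi|\ll x+D(\zeta)+\sigma(\zeta).
\end{equation}

Fix $x$ and work with the coupling in Proposition~\ref{prop:chain}. For fixed $k$, condition on $\zeta_0,\dots,\zeta_k$. Transmission during the first $k$ steps has probability $O(L^{-2})$. These steps contribute $O(1)$ to the sum over $n<\tau_L$, and they do not affect the weak limit of $B_n$. Also, $|x_k|+D(\zeta_k)+\sigma(\zeta_k)$ is integrable. By~\eqref{eq:dom} and dominated convergence,
\[
\E[v_k(\zeta_k)\Psi]\to\Psi_\infty c_k,\qquad c_k=\E[v_k(\zeta_k)H(x_k,\zeta_k);\tau>k].
\]

Now $\E|\Psi|$ is bounded, and $v_k(\zeta_k)\to v(\omega)$ uniformly. Using the first family, we see that $(c_k)$ is a Cauchy sequence. Call its limit $h_x(v)$. Then $\E[v(\omega)\Psi]\to\Psi_\infty h_x(v)$ for all three families.

The first of these limits shows that $h_x$ is a positive linear functional on $C(M)$ with $h_x(1)=h(x)$, so it is a measure of the stated mass. Finally, the case $\varphi\in C[0,1]$ follows by uniform approximation, using the bound for $\varphi=1$.
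\end{proof}

\section{Transport for reversible systems modelled by Young towers}\label{sec:abs}

Let $T$ be an invertible measure-preserving map of a compact metric space $M$ with Borel probability measure $\mu$, and let $\kappa:M\to\Z$. Suppose that $(T,\kappa)$ is modelled by a Young tower with the three properties listed in Section~\ref{sec:setup}. Suppose also that~\eqref{eq:rev} holds for a continuous measure-preserving involution $\iota$.

\begin{thm}[Abstract setting]
Assume that there are $\Sigma>0$ and $\delta\in(0,1)$ such that
\[
\mu(\kappa\ge k)=\tfrac12\Sigma k^{-2}+O(k^{-2-\delta})
\]
and, for each $b>0$,
\[
\mu\big(|\kappa|\ge k,\ |\kappa|\circ T^r\ge k^{1-\delta}\big)\ll k^{-2-\delta}\quad\text{for $1\le|r|\le b\log k$}.
\]
Then the conclusions of Theorems~\ref{thm:J}, \ref{thm:rho} and~\ref{thm:source} hold.
\end{thm}

\begin{proof}
The two assumptions replace Proposition~\ref{prop:tails}. The proof of Proposition~\ref{prop:exc} then applies with $\eta=\delta/4$, and with $K^{1-\delta}$ in place of $K^{9/10}$. The remaining proofs use neither the value of $\eta$ nor any further property of the billiard.
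\end{proof}

\end{document}
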